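\documentclass[reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\newcommand{\Case}[2]{\smallskip\noindent\textit{Case~#1:~#2}}
\newcommand{\defterm}[1]{{\em #1}}
\newcommand{\Ff}{{\mathbb F}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\xt}{{\bf x}}
\newcommand{\yt}{{\bf y}}
\newcommand{\sm}{\setminus}
\newcommand{\x}{\times}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\CAN}{CAN}
\DeclareMathOperator{\PGL}{PGL}

\begin{document}
\title[Multiply transitive sets of asymptotically sharp size]
{Multiply transitive sets of permutations of asymptotically sharp size}
\author{Claude}
\date{Autonomous unpublished manuscript}

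\keywords{Sharply transitive set, multiple transitivity, $M_{13}$,
covering array, Erd\H{o}s--Hanani problem}
\subjclass[2020]{Primary 05B40; Secondary 20B20, 05B15, 51E20}

\begin{abstract}
A set of permutations of $n$ points is $t$-transitive if each ordered
$t$-tuple of distinct points is carried to each other by some member
of the set.  Such a set has at least $n!/(n-t)!$ members.  Conway's
$M_{13}$ has exactly this size for $t=6$, but just fails to be
sextuply transitive.  We prove that for every fixed $t$ there are
$t$-transitive sets with only $(1+o(1))\,n!/(n-t)!$ members.  Thus
Jordan's theorem on sharply multiply transitive groups has no
asymptotic counterpart for sets.  The construction slides the rows of
a square board over a finite field, in a direction that depends on the
tuples to be matched, and repairs the failures with a few random
permutations.  The same method gives covering arrays of strength $t$
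on $v$ symbols with $(1+o(1))v^t$ rows and superpolynomially many
columns.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Introduction} \label{intro-section}

In Conway's puzzle~\cite{Conway}, twelve counters and a hole occupy
the thirteen points of the projective plane of order~$3$, and are
rearranged by moves along the lines through the hole.  The reachable
positions form a set $M_{13}$ of
$13\cdot12\cdot11\cdot10\cdot9\cdot8$ permutations, which contains the
Mathieu group $M_{12}$.  This is also the number of ordered sextuples
of distinct points, so there are just enough positions for six given
pieces to visit every sextuple of places.  Conway, Elkies and
Martin~\cite[Theorem~5.2]{CEM} found that they do so when the hole is
one of the six, and not otherwise.

We take up the problem behind this near miss.  Let $T(n,t)$ be the
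least size of a set of permutations of $n$ points in which every
$t$-tuple of distinct points can be sent to every other.  Counting
gives
$$
T(n,t)\ \geq\ (n)_t\ :=\ n(n-1)\cdots(n-t+1),
$$
and a set attaining this bound is \defterm{sharply $t$-transitive}.
For $t\leq3$ there are infinite families of such sets, coming from the
groups $\PGL_2(\Ff_q)$.  For $t\geq4$, Jordan~\cite{Jordan} proved that
the only sharply $t$-transitive groups are symmetric groups,
alternating groups, $M_{11}$ and~$M_{12}$.  Dropping the group axioms
has produced nothing beyond the cosets of these groups, and no set at
all is sharply sextuply transitive on $13$ points~\cite{BQ}.  One may
therefore ask whether high transitivity carries an unavoidable cost in
size.

Our main result is that asymptotically it does not:
\begin{equation} \label{headline}
T(n,t)\ =\ (1+o(1))\,(n)_t
\qquad\text{for every fixed $t$, as $n\to\infty$.}
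\end{equation}
The precise statement, Theorem~\ref{main-thm}, has a power saving in
the error term and allows $t$ to grow as fast as
$\ln n/(48\ln\ln n)$.  In particular there are sextuply transitive
sets whose size exceeds the sharp size by an arbitrarily small
proportion.

For $t\geq4$, the best earlier bound known to us is
$T(n,t)=O(t\,n^t\ln n)$, which comes from choosing permutations at
random.  Kuperberg, Lovett and Peled~\cite{KLP} obtained sets with the
stronger property of exact uniformity on $t$-tuples, but of size
$(cn)^{ct}$ for an absolute constant~$c$.  Equation~\eqref{headline}
is to sharply transitive sets what the covering form of R\"odl's
theorem~\cite{Rodl}, which settled the conjecture of Erd\H{o}s and
Hanani, is to Steiner systems.  R\"odl's method does not apply here,
because a single permutation meets about $n^t$ of the $n^{2t}$
requirements, far too many for a random greedy packing.

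We start in Section~\ref{game-section} with a sliding game on a square
board.  Its $n^t$ positions match almost all pairs of $t$-tuples, but
two counters in the same row defeat it.  The remedy, prepared in
Section~\ref{direction-section}, is to divide the pairs of tuples among
many smaller games whose rows run in different directions.  The
directions are arranged so that every remaining failure is visible on
just two counters, and so that one family of affine maps is biased
towards all these failures at once.  A few random permutations then
repair them.

In Section~\ref{array-section} we apply this idea to arbitrary
functions in place of permutations, that is, to \defterm{covering
arrays}.  An array of strength $t$ on $v$ symbols needs $v^t$ rows, and
with exactly $v^t$ rows it has at most $v+t-1$ columns~\cite{Bush}.
We show that $(1+o(1))v^t$ rows suffice for as many as
$\exp(\exp(\frac12\sqrt{\ln v}))$ columns.  For a number $k$ of columns
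tending to infinity, the best bounds we know for $t\geq3$ and large $v$
are of order $t\,v^t\ln k/\ln v$ \cite{CLS,DM}.
Theorem~\ref{array-thm} replaces the denominator by
$\exp(\frac12\sqrt{\ln v})$.

The proof of \eqref{headline} is completed in
Section~\ref{transitive-section}.  In Section~\ref{statistics-section}
we deduce that almost $t$-wise independent permutations exist with
asymptotically the least possible number of members, and we show that
some restriction on $t$ is necessary.  Our results do not decide
whether any further \emph{exactly} sharp sets exist.

Several ingredients are borrowed.  The sliding game is the two-round
Feistel construction, analysed with limited independence by Naor and
Reingold~\cite{NR}.  Affine hyperplanes are a standard source of
covering designs~\cite{GKP}.  The root count in
Proposition~\ref{omnibus-prop} is the one that produces scattered
subspaces~\cite{BL}, and the last step in the proof of
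Theorem~\ref{array-thm} is the familiar composition with a perfect hash
family.  The way in which directions are tied to hyperplanes, and the
resulting repair step, are new as far as we know.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Transitive sets and the sliding game} \label{game-section}
\subsection{Transitive sets and covering arrays}

Throughout the paper $t\geq2$ is an integer.  A \defterm{$t$-tuple} in
a set $X$ is an ordered list $\xt=(x_1,\dots,x_t)$ of \emph{distinct}
elements of~$X$.  For a function $\phi$ on $X$ we put
$\phi(\xt)=(\phi(x_1),\dots,\phi(x_t))$.

\begin{defn}
Let $X$ and $Y$ be finite sets with $|X|\geq t$.
\begin{enumerate}
\item A set $S$ of permutations of $X$ is \defterm{$t$-transitive} if
for all $t$-tuples $\xt,\yt$ in $X$ there is some $\pi\in S$ with
$\pi(\xt)=\yt$.  The least size of such a set is $T(|X|,t)$.
\item A set $\Phi$ of functions $X\to Y$ is a \defterm{covering array}
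of strength $t$ if for every $t$-tuple $\xt$ in $X$ and every
$\yt\in Y^t$, repetitions allowed, there is some $\phi\in\Phi$ with
$\phi(\xt)=\yt$.  The least size of such a set is $\CAN(t,|X|,|Y|)$.
\end{enumerate}
\end{defn}

The first definition is the one used in~\cite{CEM}.  In their terms, it
says that every $t$-tuple is a universal donor.  In the second, the
elements of $\Phi$, $X$ and $Y$ are traditionally called rows, columns
and symbols.  It is convenient to normalize by the trivial lower bound,
and to write
$$
I(k,v)\ =\ \CAN(t,k,v)/v^t\ \geq\ 1 .
$$

\begin{lemma} \label{basic-lemma}
\begin{enumerate}
\item \label{mono-T} If $t\leq n\leq N$, then $T(n,t)\leq T(N,t)$.
\item \label{mono-CAN} $\CAN(t,k,v)$ is nondecreasing in $k$ and in $v$.
\item \label{polys} If $q$ is a prime power and $t\leq k\leq q$, then
$I(k,q)=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
\begin{enumerate}
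\item Let $X\subseteq X'$, and let $S$ be $t$-transitive on $X'$.
Restrict each $\pi\in S$ to $X\cap\pi^{-1}(X)$, and extend the
restriction arbitrarily to a permutation of $X$.  The resulting set is
$t$-transitive on $X$.
\item Restrict the functions to a subset of $X$, or compose them with a
surjection from $Y$ to a smaller set.
\item Take $X\subseteq Y=\Ff_q$.  By interpolation, the $q^t$
polynomials of degree less than $t$ form a covering array. \qedhere
\end{enumerate}
\end{proof}

The repairs will rest on the following standard observation.

\begin{lemma} \label{random-lemma}
Suppose that there are at most $D$ requirements, where $D\geq 1$, and
that a certain random object meets each of them with probability at
least $\rho>0$.  Then there is a set of at most $\rho^{-1}\ln D+1$
objects such that each requirement is met by one of them.
\end{lemma}

\begin{proof}
Take $N=\lfloor\rho^{-1}\ln D\rfloor+1$ independent samples.  The
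expected number of requirements left unmet is at most $De^{-\rho N}<1$.
\end{proof}

For uniformly random permutations we have $\rho=1/(n)_t$, which gives
the bound $O(t\,n^t\ln n)$ quoted above.  To obtain $o(n^t)$ from the
lemma, we shall need to raise $\rho$ by a factor much larger than
$\ln n$.

\subsection{The sliding game} \label{sliding-subsection}

Place a counter on each point $(u,w)$ of the board $\Ff_q\x\Ff_q$.
Rows are the sets on which $w$ is constant, and columns those on which
$u$ is constant.  Given polynomials $f$ and $g$ of degree less
than~$t$, slide each row $w$ along itself by $f(w)$, and then slide
each column $u$ along itself by $g(u)$.  This gives the permutation
$$
(u,w)\ \longmapsto\ \bigl(u+f(w),\ w+g(u+f(w))\bigr).
$$
It carries $(u,w)$ to $(u^*,w^*)$ if and only if $f(w)=u^*-u$ and
$g(u^*)=w^*-w$.  So if the points of $\xt$ lie in different rows and
those of $\yt$ lie in different columns, then exactly one of the
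$q^{2t}$ pairs $(f,g)$ carries $\xt$ to~$\yt$.

\begin{prop} \label{warmup-prop}
If $q\geq t^2-t+1$ is a prime power, then
$T(q^2,t)\leq(t^2-t+1)\,q^{2t}$.
\end{prop}

\begin{proof}
For $c\in\Ff_q$, give the point $(x',x'')\in\Ff_q^2$ the coordinates
$u=x''-(c+1)x'$ and $w=x''-cx'$.  Two distinct points share a row for
at most one $c$, and share a column for at most one $c$.  Hence a given
pair $(\xt,\yt)$ is unsuitable for at most $2\binom t2$ values of $c$.
It is enough to play the game for $t^2-t+1$ different values.
\end{proof}

\begin{example}
For prime powers $q\geq31$, there is a sextuply transitive set of at
most $31n^6$ permutations of $n=q^2$ points.
\end{example}

The constant factor cannot be removed by adding a few permutations to a
single game.  If $x_1$ and $x_2$ share a row, the game preserves the
difference of their $u$-coordinates.  The tuple $\xt$ then reaches at
most $n^t/q$ places, and nearly $n^t$ more permutations are needed for
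this one tuple.  Almost every member of an asymptotically sharp set has
to be useful to any given $\xt$.  We must therefore vary the rows from
one part of the set to another, while keeping the parts from
duplicating each other's work.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Labels, hyperplanes, and directions} \label{direction-section}

Let $p$ be a prime and $s\geq t$ an integer.  Put
$$
E=\Ff_{p^s},\qquad X=E^2,\qquad \Gamma=\Ff_p^{\,t},
$$
and let $\Tr\colon E\to\Ff_p$ be the trace.  We write the points of $X$
as $x=(x',x'')$, and regard $X$ as a vector space over $E$.  Fix an
$\Ff_p$-linear surjection $\kappa\colon E\to\Gamma$.  The
\defterm{label} of $x\in X$ is
$$
\theta(x)\ =\ \kappa\bigl(x'+(x'')^p\bigr)\ \in\ \Gamma .
$$
The map $\theta$ is $\Ff_p$-linear and onto, so each of its fibres has
$|X|/p^t$ points.

The trace form is nondegenerate.  So for each linear functional
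$\ell\colon\Gamma\to\Ff_p$ there is a unique $z_\ell\in E$ such that
$\ell(\kappa(a))=\Tr(z_\ell a)$ for all $a\in E$.  The map
$\ell\mapsto z_\ell$ is injective, because $\kappa$ is onto.  Define
\begin{equation} \label{define-h}
h_\ell\colon X\to E,\qquad
h_\ell(x)\ =\ (z_\ell x')^p+z_\ell\,(x'')^p .
\end{equation}
This map is $\Ff_p$-linear, and $h_\ell(\lambda x)=\lambda^ph_\ell(x)$
for $\lambda\in E$.  For $\ell\neq0$ its fibres form a class of
parallel lines in the affine plane $E^2$.  We call them the
\defterm{$\ell$-rows}.

Finally, let $\LL$ be a set of representatives for the nonzero
functionals on $\Gamma$ up to scalars.  The pairs
$(\ell,\beta)\in\LL\x\Ff_p$ correspond to the affine hyperplanes
$\ell^{-1}(\beta)$ of $\Gamma$.

\begin{prop} \label{omnibus-prop}
Let $\ell\in\LL$.  Then:
\begin{enumerate}
\item \label{coordinates}
The map $x\mapsto(h_\ell(x),x')$ is a bijection from $X$ to $E\x E$.
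\item \label{trace}
$\ell(\theta(x))=\Tr h_\ell(x)$ for all $x\in X$.
\item \label{onto}
If $d\in X$ is nonzero and $h_\ell(d)=0$, then the $\Ff_p$-linear map
$\lambda\mapsto\theta(\lambda d)$ sends $E$ onto $\ker\ell$.
\item \label{hyperplanes}
Any $t$ vectors of $\Gamma$, distinct or not, lie in a common affine
hyperplane.  The number of affine hyperplanes is less than
$p^{t+1}/(p-1)$.
\end{enumerate}
\end{prop}

\begin{proof}
\begin{enumerate}
\item Since $z_\ell\neq0$, the map $x''\mapsto h_\ell(x',x'')$ is a
bijection of $E$ for each $x'$.

\item We have $\ell(\theta(x))=\Tr(z_\ell x')+\Tr(z_\ell(x'')^p)$, and
$\Tr(a)=\Tr(a^p)$ for all $a\in E$.  This argument applies to every
functional on $\Gamma$.

\item Let $W=\theta(Ed)$, a subspace of $\Gamma$.  For any functional
$m$ on $\Gamma$, part~(\ref{trace}) gives
$$
m(\theta(\lambda d))\ =\ \Tr\bigl(\lambda^ph_m(d)\bigr).
$$
As $\lambda^p$ runs through all of $E$, the functional $m$ vanishes on
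$W$ if and only if $h_m(d)=0$.  This says that $z_m$ is a root of
$$
(d')^pZ^p+(d'')^pZ ,
$$
a nonzero polynomial in $Z$ of degree at most $p$.  Hence at most $p$
functionals vanish on $W$.  The $p$ multiples of $\ell$ do so, and
therefore $W=\ker\ell$.

\item The differences between the first vector and the others span a
subspace of dimension at most $t-1$, on which some member of $\LL$
vanishes.  The number of hyperplanes is $p\,|\LL|=p(p^t-1)/(p-1)$.
\qedhere
\end{enumerate}
\end{proof}

Part~(\ref{onto}) is the heart of the matter.  Take two distinct points
in the same $\ell$-row, and multiply both by a random scalar.  The
difference of their labels is then uniformly distributed on $\ker\ell$,
so each vector of $\ker\ell$ is $p$ times as likely as it would be for
a random pair of points.  One random scalar produces this bias for all
$\ell$ simultaneously.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

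\section{Covering arrays with many columns} \label{array-section}

In this section we show that the number of columns of a covering array
can be squared at almost no cost in the normalized size $I$, provided
that the number of symbols is multiplied by~$p$.

\begin{prop} \label{squaring-prop}
Let $p$ be a prime, let $s\geq t$, and let $v$ be a positive multiple
of~$p^t$.  Then
$$
I(p^{2s},v)\ \leq\ \frac{p}{p-1}\,I(p^s,v/p)
\ +\ \frac{3t^3\ln(p^{2s}v)}{p}.
$$
\end{prop}

\begin{proof}
We use the notation of Section~\ref{direction-section}, with $X$ as the
set of columns.  Let $Y$ be a set of $v$ symbols, and choose a map
$\eta\colon Y\to\Gamma$ whose fibres all have size $v/p^t$.  For each
$(\ell,\beta)\in\LL\x\Ff_p$, the set
$$
Y_{\ell,\beta}\ =\ \{y\in Y \mid \ell(\eta(y))=\beta\}
$$
has $v/p$ elements.  Let $\Phi_{\ell,\beta}$ be a smallest covering
array of functions $E\to Y_{\ell,\beta}$, and put
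$$
\Phi_1\ =\ \{\phi\circ h_\ell \mid (\ell,\beta)\in\LL\x\Ff_p,\
\phi\in\Phi_{\ell,\beta}\}.
$$
By Proposition~\ref{omnibus-prop}(\ref{hyperplanes}),
\begin{equation} \label{phi-one}
|\Phi_1|\ \leq\ \frac{p^{t+1}}{p-1}\,I(p^s,v/p)\,(v/p)^t
\ =\ \frac{p}{p-1}\,I(p^s,v/p)\,v^t .
\end{equation}

Let $\xt$ be a $t$-tuple in $X$ and let $\yt\in Y^t$.  Some
$Y_{\ell,\beta}$ contains all the $y_i$.  If the values $h_\ell(x_i)$
are distinct, then a member of $\Phi_1$ sends $\xt$ to $\yt$.  So any
pair $(\xt,\yt)$ missed by $\Phi_1$ satisfies
\begin{equation} \label{array-exception}
h_\ell(x_i-x_j)=0 \qquad\text{and}\qquad \eta(y_i)-\eta(y_j)\in\ker\ell
\end{equation}
for some $\ell\in\LL$ and some $i\neq j$.

To deal with these pairs, define a random function $\phi\colon X\to Y$
as follows.  Choose $\lambda\in E$ and $\gamma\in\Gamma$ uniformly, and
form a set $R\subseteq X$ by including each point with probability
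$1/t$, all choices being independent.  Then, independently for each
$x$, choose $\phi(x)$ uniformly from
$\eta^{-1}(\theta(\lambda x)+\gamma)$ if $x\in R$, and uniformly from
$Y$ if $x\notin R$.

Suppose that \eqref{array-exception} holds; after renumbering, $i=1$
and $j=2$.  By Proposition~\ref{omnibus-prop}(\ref{onto}), the equation
$\theta(\lambda(x_1-x_2))=\eta(y_1)-\eta(y_2)$ has probability
$p^{1-t}$.  Given $\lambda$, the equation
$\theta(\lambda x_1)+\gamma=\eta(y_1)$ has probability $p^{-t}$.  The
two together imply $\theta(\lambda x_2)+\gamma=\eta(y_2)$.  The
probability that $R$ contains $x_1$ and $x_2$ but no other entry of
$\xt$ is
$$
t^{-2}(1-1/t)^{t-2}\ \geq\ 1/(et^2).
$$
When all three events occur, $\phi(\xt)=\yt$ with probability
$(p^t/v)^2v^{2-t}$.  Thus
$$
\Pr[\phi(\xt)=\yt]\ \geq\
p^{1-t}\cdot p^{-t}\cdot\frac1{et^2}\cdot\frac{p^{2t}}{v^t}
\ =\ \frac{p}{et^2v^t}.
$$
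There are at most $(p^{2s}v)^t$ pairs $(\xt,\yt)$.  By
Lemma~\ref{random-lemma}, those missed by $\Phi_1$ can be covered by
at most
$$
\frac{et^3v^t\ln(p^{2s}v)}{p}+1\ \leq\ \frac{3t^3v^t\ln(p^{2s}v)}{p}
$$
further functions.  Adding this to \eqref{phi-one} proves the
proposition.
\end{proof}

The construction of transitive sets needs only one application of this
proposition.

\begin{cor} \label{one-step-cor}
For every prime $p$,
$$
I(p^{t+2},p^{t+1})\ \leq\ \frac{p}{p-1}+\frac{3t^3(3t+1)\ln p}{p}.
$$
\end{cor}

\begin{proof}
Since $t+2\leq2t$, the left side is at most $I(p^{2t},p^{t+1})$.  Apply
Proposition~\ref{squaring-prop} with $s=t$ and $v=p^{t+1}$, noting that
$I(p^t,p^t)=1$ by Lemma~\ref{basic-lemma}(\ref{polys}).
\end{proof}

Repeated application gives much more.

\begin{thm} \label{array-thm}
Fix $t\geq2$, and put $L=\frac12\sqrt{\ln v}$.  The following hold as
$v\to\infty$, with error terms independent of $k$.
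\begin{enumerate}
\item If $t\leq k\leq\exp(e^L)$, then $\CAN(t,k,v)=(1+o(1))\,v^t$.
\item For all $k\geq t$,
$$
\CAN(t,k,v)\ \leq\ (1+o(1))\,\bigl(1+t\,e^{-L}\ln k\bigr)\,v^t .
$$
\end{enumerate}
\end{thm}

\begin{proof}
(1) Let $m=\lceil L/\ln2\rceil$, so that $e^L\leq2^m<2e^L$, and choose
a prime $p$ with $e^{2L}\leq p\leq2e^{2L}$.  Then
$$
\ln p^{t+m}\ =\ (1+o(1))\,\frac{2L^2}{\ln2}
\ =\ (1+o(1))\,\frac{\ln v}{2\ln2}.
$$
Since $2\ln2>1$, we have $p^{t+m}=o(v)$.  So the least multiple $v_m$
of $p^{t+m}$ with $v_m\geq v$ is $(1+o(1))v$.  For $0\leq j\leq m$ put
$$
v_j=v_m/p^{m-j},\qquad k_j=p^{2^jt}.
$$
Each $v_j$ is a multiple of $p^t$.  In particular $v_0\geq k_0$, and
$v_0\to\infty$.  The least prime $q\geq v_0$ is $(1+o(1))v_0$ by the
prime number theorem, and $\CAN(t,k_0,v_0)\leq q^t$ by
Lemma~\ref{basic-lemma}.  Hence $I(k_0,v_0)=1+o(1)$.

For $1\leq j\leq m$, Proposition~\ref{squaring-prop} with $s=2^{j-1}t$
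bounds $I(k_j,v_j)$ in terms of $I(k_{j-1},v_{j-1})$.  Combining these
bounds gives
$$
I(k_m,v_m)\ \leq\ \Bigl(\frac p{p-1}\Bigr)^{m}
\Bigl(I(k_0,v_0)+\frac{3mt^3\ln(k_mv_m)}{p}\Bigr).
$$
Here $m=O(L)$, $\ln(k_mv_m)=O(Le^L)$ and $p\geq e^{2L}$, so the right
side is $1+o(1)$.  By monotonicity,
$\CAN(t,k_m,v)\leq(1+o(1))v^t$.  This proves (1), since
$\ln k_m\geq e^Lt\ln p\geq e^L$.

(2) A random function from a $k$-set to a $k_m$-set fails to be
injective on a given $t$-set with probability at most $t^2/k_m$.  For
large $v$ this is at most $\exp(-e^L)$.  Take
$N=\lfloor te^{-L}\ln k\rfloor+1$ such functions independently.  The
expected number of $t$-sets on which none is injective is at most
$k^t\exp(-Ne^L)<1$, so for some choice there is no such $t$-set.
Composing these $N$ functions with the members of a covering array on
$k_m$ columns shows that $\CAN(t,k,v)\leq N\CAN(t,k_m,v)$.
\end{proof}

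%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Almost sharp transitivity} \label{transitive-section}

We return to permutations.  In the first two subsections $p$ is any
prime, and we use the notation of Section~\ref{direction-section} with
$$
s=t+2,\qquad n=|X|=p^{2t+4}.
$$

\begin{defn}
An ordered pair $(\xt,\yt)$ of $t$-tuples in $X$ is
\defterm{exceptional} if there are $\ell\in\LL$ and indices $i\neq j$
such that
\begin{equation} \label{exceptional}
h_\ell(x_i)=h_\ell(x_j)\qquad\text{and}\qquad
\ell(\theta(y_i))=\ell(\theta(y_j)).
\end{equation}
\end{defn}

\subsection{The games attached to hyperplanes}

Choose an $\Ff_p$-linear identification $E=\Ff_p\oplus V$ in which the
first coordinate is the trace.  Thus $|V|=p^{t+1}$.  Let $F$ be the set
of polynomial functions $E\to E$ of degree less than $t$, and let $G$
be a smallest covering array of functions $E\to V$.  We regard $V$ as
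the subspace $0\oplus V$ of $E$.

Fix $\ell\in\LL$.  By Proposition~\ref{omnibus-prop}(\ref{coordinates}),
the points of $X$ can be given coordinates
$$
x=(a,u;\,b,w),\qquad\text{where}\quad
h_\ell(x)=(a,u),\quad x'=(b,w),
$$
with $a,b\in\Ff_p$ and $u,w\in V$.  By
Proposition~\ref{omnibus-prop}(\ref{trace}), $a=\ell(\theta(x))$.  We
allow two kinds of moves.  For a function $f\colon E\to E$, the
\defterm{slide} $\sigma_f$ fixes $(a,u)$ and adds $f(a,u)$ to $(b,w)$;
it moves each $\ell$-row along itself.  For $\beta\in\Ff_p$, the
\defterm{turn} is
$$
\tau_\beta\colon(a,u;\,b,w)\ \longmapsto\ (a+\beta,w;\,b,u).
$$
Both moves are permutations of $X$.  Put
$$
S_{\ell,\beta}\ =\ \{\sigma_g\circ\tau_\beta\circ\sigma_f \mid
f\in F,\ g\in G\},
$$
and let $S_1$ be the union of these sets over all
$(\ell,\beta)\in\LL\x\Ff_p$.

\begin{prop} \label{games-prop}
\begin{enumerate}
\item $|S_1|\leq\bigl(1+10t^3(\ln n)/p\bigr)\,n^t$.
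\item If neither $(\xt,\yt)$ nor $(\yt,\xt)$ is exceptional, then some
member of $S_1$ carries $\xt$ to $\yt$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) We have $|F|=p^{(t+2)t}$ and
$|G|=I(p^{t+2},p^{t+1})\,p^{(t+1)t}$, so that
$$
|S_{\ell,\beta}|\ \leq\ I(p^{t+2},p^{t+1})\,(n/p)^t .
$$
Also $(3t+1)\ln p\leq\frac32\ln n$.  By
Proposition~\ref{omnibus-prop}(\ref{hyperplanes}) and
Corollary~\ref{one-step-cor},
$$
\frac{|S_1|}{n^t}\ \leq\ \frac p{p-1}
\Bigl(\frac p{p-1}+\frac{9t^3\ln n}{2p}\Bigr)
\ \leq\ 1+\frac6p+\frac{9t^3\ln n}{p}.
$$
The claim follows because $t^3\ln n\geq6$.

(2) The $t$ vectors $\theta(y_i)-\theta(x_i)$ lie in some hyperplane
$\ell^{-1}(\beta)$.  In the coordinates belonging to this $\ell$, write
$$
x_i=(a_i,u_i;\,b_i,w_i),\qquad y_i=(a_i^*,u_i^*;\,b_i^*,w_i^*).
$$
Then $a_i^*=a_i+\beta$ for every $i$.

Suppose that $h_\ell(x_i)=h_\ell(x_j)$ with $i\neq j$.  Then $a_i=a_j$,
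so $a_i^*=a_j^*$, and $(\xt,\yt)$ is exceptional.  In the same way,
$h_\ell(y_i)=h_\ell(y_j)$ would make $(\yt,\xt)$ exceptional.  Hence
the $t$ elements $(a_i,u_i)$ of $E$ are distinct, and so are the $t$
elements $(a_i^*,u_i^*)$.  We may therefore choose $f\in F$ and
$g\in G$ with
$$
f(a_i,u_i)=(b_i^*-b_i,\ u_i^*-w_i),\qquad
g(a_i^*,u_i^*)=(0,\ w_i^*-u_i)
$$
for all $i$.  The three moves then act as follows:
$$
x_i\ \overset{\sigma_f}{\longmapsto}\ (a_i,u_i;\,b_i^*,u_i^*)
\ \overset{\tau_\beta}{\longmapsto}\ (a_i^*,u_i^*;\,b_i^*,u_i)
\ \overset{\sigma_g}{\longmapsto}\ y_i . \qedhere
$$
\end{proof}

It is for the last slide that we needed Section~\ref{array-section}.
The functions in $G$ have $p$ times as many arguments as values, which
is beyond the reach of polynomial interpolation.

\subsection{The exceptional pairs}

\begin{prop} \label{repair-prop}
There is a set $S_2$ of at most $31t^3n^t(\ln n)/p$ permutations of $X$
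such that for every exceptional pair $(\xt,\yt)$, some member of $S_2$
carries $\xt$ to~$\yt$.
\end{prop}

\begin{proof}
Make the following independent choices: a uniform nonzero scalar
$\lambda\in E$; a uniform vector $c\in X$; a permutation $\xi$ of $X$,
uniform among those mapping each fibre of $\theta$ to itself; and a set
$R\subseteq X$ that contains each point independently with probability
$1/t$.  Put
$$
\pi_0(x)\ =\ \xi(\lambda x+c),
$$
and let $\pi$ be uniform among the permutations of $X$ that agree with
$\pi_0$ on $R$.

Let $(\xt,\yt)$ be exceptional.  After renumbering, \eqref{exceptional}
holds with $i=1$ and $j=2$.  We first consider these two counters.  The
vector $d=x_1-x_2$ is nonzero, $h_\ell(d)=0$, and
$\theta(y_1-y_2)\in\ker\ell$.  By
Proposition~\ref{omnibus-prop}(\ref{onto}), the equation
$$
\theta(\lambda d)\ =\ \theta(y_1-y_2)
$$
has $p^{s-(t-1)}=p^3$ solutions $\lambda\in E$.  At least $p^3-1$ of
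them are nonzero, so the equation holds with probability at least
$\frac12p^{1-t}$.  Given $\lambda$, we have
$\theta(\lambda x_1+c)=\theta(y_1)$ with probability $p^{-t}$.

When both equations hold, $\lambda x_1+c$ and $\lambda x_2+c$ are
distinct points with the same labels as $y_1$ and $y_2$ respectively.
The fibres of $\theta$ have size $n/p^t$.  So, whether or not the two
labels coincide, $\xi$ takes these points to $y_1$ and $y_2$ with
probability at least $(p^t/n)^2$.  Therefore
\begin{equation} \label{pair-bias}
\Pr[\pi_0(x_1)=y_1\text{ and }\pi_0(x_2)=y_2]\ \geq\ \frac{p}{2n^2}.
\end{equation}

Now fix any $\pi_0$ for which this event occurs.  The points $x_i$ and
$\pi_0^{-1}(y_i)$ with $3\leq i\leq t$ number at most $2t-4$, and none
of them is $x_1$ or $x_2$.  The probability that $R$ contains $x_1$ and
$x_2$ and avoids all these points is at least
$$
t^{-2}(1-1/t)^{2t-4}\ \geq\ 1/(e^2t^2).
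$$
For such an $R$, the permutation $\pi$ sends $x_1,x_2$ to $y_1,y_2$,
and restricts to a uniformly random bijection from $X\sm R$ to
$X\sm\pi_0(R)$.  The first of these sets contains $x_3,\dots,x_t$ and
the second contains $y_3,\dots,y_t$.  So $\pi(x_i)=y_i$ for all
$i\geq3$ with probability at least $n^{2-t}$.  Together with
\eqref{pair-bias}, this gives
$$
\Pr[\pi(\xt)=\yt]\ \geq\ \frac{p}{2e^2t^2n^t}\ \geq\ \frac{p}{15t^2n^t}.
$$
There are at most $n^{2t}$ exceptional pairs.  By
Lemma~\ref{random-lemma}, we can find $S_2$ with
$|S_2|\leq30t^3n^t(\ln n)/p+1$, which is within the stated bound.
\end{proof}

If $(\yt,\xt)$ is exceptional, then the inverse of some member of $S_2$
carries $\xt$ to~$\yt$.  So by Propositions~\ref{games-prop}
and~\ref{repair-prop}, the set $S_1\cup S_2\cup S_2^{-1}$ is
$t$-transitive, and we obtain:

\begin{thm} \label{prime-thm}
Let $t\geq2$, let $p$ be a prime, and let $n=p^{2t+4}$.  Then
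$$
T(n,t)\ \leq\ \Bigl(1+\frac{72\,t^3\ln n}{p}\Bigr)\,n^t .
$$
\end{thm}

\subsection{Arbitrary degree}

To pass to all $n$ we use a consequence of Ingham's theorem on gaps
between primes~\cite{Ingham}: there is a constant $P_0$ such that for
every real $P\geq P_0$, the interval $[P,\,P+P^{2/3}]$ contains a
prime.

\begin{thm} \label{main-thm}
There is an absolute constant $C$ such that for all $t\geq2$ and all
$n\geq t^{48t}$,
$$
(n)_t\ \leq\ T(n,t)\ \leq\ \bigl(1+C\,n^{-1/(24t)}\bigr)\,(n)_t .
$$
In particular, $T(n,t)=(1+o(1))\,n!/(n-t)!$ as $n\to\infty$, uniformly
for $2\leq t\leq\ln n/(48\ln\ln n)$.
\end{thm}

\begin{proof}
The lower bound holds because a fixed $t$-tuple must have $(n)_t$
different images.  For the upper bound put $P=n^{1/(2t+4)}$.  Since
$2t+4\leq4t$, we have
$$
P\ \geq\ n^{1/(4t)}\ \geq\ t^{12}.
$$

\Case{1}{$P<P_0$}.  Then $t<P_0^{1/12}$ and $n<P_0^{2t+4}$.  Only
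finitely many pairs $(n,t)$ arise, and they are accounted for by
enlarging $C$.

\Case{2}{$P\geq P_0$}.  Choose a prime $p$ with
$P\leq p\leq P+P^{2/3}$, and let $N=p^{2t+4}\geq n$.  By
Lemma~\ref{basic-lemma}(\ref{mono-T}) and Theorem~\ref{prime-thm},
$$
\frac{T(n,t)}{(n)_t}\ \leq\
\Bigl(1+\frac{72\,t^3\ln N}{p}\Bigr)\cdot\frac{N^t}{n^t}\cdot
\frac{n^t}{(n)_t}.
$$
We estimate the three factors using $t^2\leq P^{1/6}$:
\begin{gather*}
\frac{t^3\ln N}{p}\ \leq\ \frac{4t^4\ln(2P)}{P}
\ \leq\ \frac{4\ln(2P)}{P^{2/3}},\\
\frac{N^t}{n^t}\ \leq\ \bigl(1+P^{-1/3}\bigr)^{4t^2}
\ \leq\ \exp\bigl(4P^{-1/6}\bigr),\qquad
\frac{(n)_t}{n^t}\ \geq\ 1-\frac{t^2}{n}\ \geq\ 1-P^{-5/6}.
\end{gather*}
Each factor is thus $1+O(P^{-1/6})$, with an absolute implied constant,
and $P^{-1/6}\leq n^{-1/(24t)}$.  This proves the upper bound.

Finally, if $2\leq t\leq\ln n/(48\ln\ln n)$ and $n$ is large, then
$n\geq t^{48t}$ and $n^{-1/(24t)}\leq(\ln n)^{-2}$.
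\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Statistical properties and limitations} \label{statistics-section}
\subsection{Almost independent permutations}

A set $S$ of permutations is \defterm{$\epsilon$-almost $t$-wise
independent} if, for every $t$-tuple $\xt$, the image of $\xt$ under a
uniformly random member of $S$ is within total variation distance
$\epsilon$ of a uniformly random $t$-tuple; see~\cite{KNR,NR}.  Such a
set has at least $(1-\epsilon)(n)_t$ members, since the images must
include that many different tuples.  A random set of about this size is
far from adequate, as a given $\xt$ misses a proportion of about $1/e$
of its targets.  Theorem~\ref{main-thm} shows that the counting bound
is nevertheless asymptotically attained.

\begin{cor} \label{independent-cor}
Let $t\geq2$ and $n\geq t^{48t}$, and put $\epsilon=Cn^{-1/(24t)}$.
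There is a $t$-transitive set $S$ of at most $(1+\epsilon)(n)_t$
permutations of $n$ points with the following properties.
\begin{enumerate}
\item For every $\xt$, all but at most $\epsilon(n)_t$ tuples $\yt$ are
the image of $\xt$ under exactly one member of $S$.  The same holds
with the roles of $\xt$ and $\yt$ exchanged.
\item $S$ is $\epsilon$-almost $t$-wise independent.
\end{enumerate}
\end{cor}

\begin{proof}
Take $S$ from Theorem~\ref{main-thm}, and let $r(\xt,\yt)\geq1$ be the
number of its members that carry $\xt$ to $\yt$.  Summing
$r(\xt,\yt)-1$ over either variable gives
$|S|-(n)_t\leq\epsilon(n)_t$, which proves (1).  For (2), every $\yt$
has probability at least $1/|S|$ of being the image of $\xt$.  The total
variation distance is therefore at most $1-(n)_t/|S|\leq\epsilon$.
\end{proof}

\subsection{Very high transitivity}

The conclusion of Theorem~\ref{main-thm} cannot hold for all $t$,
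because an obstruction in small degree persists in every larger degree.

\begin{prop}
For all $n\geq6$, we have $T(n,n-4)\geq\frac{31}{30}\,(n)_{n-4}$.
\end{prop}

\begin{proof}
Let $t\geq3$ and let $S$ be $t$-transitive on $X$.  For $x,y\in X$, the
members of $S$ sending $x$ to $y$ restrict to bijections from
$X\sm\{x\}$ to $X\sm\{y\}$.  Once these two sets are identified, the
restrictions form a $(t-1)$-transitive set.  Summing over $y$ gives
$T(n,t)\geq n\,T(n-1,t-1)$, and so $T(n,n-4)\geq(n!/6!)\,T(6,2)$.  A
sharply $2$-transitive set of degree $6$ would give an affine plane of
order $6$, which does not exist~\cite{Tarry}.  Hence $T(6,2)\geq31$.
\end{proof}

We do not know where, between $t\approx\ln n/\ln\ln n$ and $t=n-4$, the
ratio $T(n,t)/(n)_t$ ceases to tend to~$1$.  Nor do we obtain the
packing analogue of \eqref{headline}, in which any two permutations
agree on fewer than $t$ points: two members of $S_{\ell,\beta}$ can
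agree on a whole row.  For exactly sharp sets, Theorem~\ref{main-thm}
gives information of a negative kind.  If they fail to exist for some
fixed $t\geq4$ and all large $n$, then no proof of this fact can show
that $T(n,t)$ exceeds $(n)_t$ by a fixed proportion.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\end{document}
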